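# Unit disk graphs have no implicit representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that adjacency labels for $n$-vertex unit disk graphs need $(\log n)^{2-o(1)}$ bits. The same holds for disk graphs, segment intersection graphs, 2-dot product graphs and bipartite graphs of sign-rank 3. Hence none of these classes has an implicit representation, or an induced-universal graph of polynomial size. This settles a problem open since at least 2003 and gives natural counterexamples to the Implicit Graph Conjecture. We also prove that for every $C$ there is a $d$ such that $C_4$-free bipartite graphs of sign-rank at most $d$ need labels of $(\log n)^C$ bits. The best previous lower bound for any semialgebraic class was $\Omega(\log n)$.

## 1. Introduction

Logarithms are to base 2, and $[n]=\{1,\dots,n\}$.

For a graph class $\mathcal G$, let $\operatorname{lab}_{\mathcal G}(n)$ be the least $w$ for which there is a decoder $\mathrm{Dec}:\{0,1\}^w\times\{0,1\}^w\to\{0,1\}$ with the following property. Every $G\in\mathcal G$ with at most $n$ vertices has a labeling $\ell:V(G)\to\{0,1\}^w$ such that, for distinct vertices $u,v$,
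$$\mathrm{Dec}(\ell(u),\ell(v))=1\iff uv\in E(G).$$
We place no computational restriction on the decoder or the labeling. The class has an *implicit representation* if $\operatorname{lab}_{\mathcal G}(n)=O(\log n)$. Equivalently, some graph on $n^{O(1)}$ vertices contains all $n$-vertex members of $\mathcal G$ as induced subgraphs [KNR92, Mul88].

### Previous work

The Implicit Graph Conjecture [KNR92, Spi03] asserted that every hereditary class with $2^{O(n\log n)}$ graphs on $n$ vertices has an implicit representation. Its main test cases were geometric: unit disk graphs, disk graphs, segment intersection graphs, dot product graphs, and more generally semialgebraic graphs and graphs of bounded sign-rank [Spi03, Cha16, Alo24]. Warren's theorem [War68] shows that all of them satisfy the counting hypothesis.

Here the *sign-rank* of a bipartite graph is the least rank of a real matrix that is positive on its edges and negative on its non-edges. A *2-dot product graph* has vectors $x_v\in\mathbb R^2$, with $uv$ an edge exactly when $\langle x_u,x_v\rangle\ge1$.

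Hatami and Hatami [HH22] refuted the conjecture by a non-constructive argument, which does not apply to the geometric classes. For these classes the following was known.

- Writing down coordinates can take exponentially many bits (McDiarmid and Müller [MM13], Kang and Müller [KM12]). This rules out only one kind of labeling.
- The best upper bounds are due to Cardinal and Sharir [CS26], improving on Fitch [Fit19] and Alon [Alo24]. They give $O(n^{1-2/(d+1)+\varepsilon})$ bits for $d$-dimensional semialgebraic classes, and $O(n^{1/3+\varepsilon})$ bits for unit disk graphs and segment intersection graphs.
- The best lower bound was the counting bound $\Omega(\log n)$. Finding any better one is left open in [CS26].
- Harms and Zamaraev [HZ24] gave implicit representations for *stable* classes of unit disk graphs and of graphs of sign-rank 3. A class is stable if it does not contain arbitrarily large half-graphs as semi-induced subgraphs. They asked whether stability can be dropped, and noted that no explicit non-trivial lower bound for implicit representations was known.

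### Results

**Theorem 1.** *Let $\mathcal G$ be any of the following classes: point–halfplane incidence graphs, bipartite graphs of sign-rank at most 3, unit disk graphs, disk graphs, segment intersection graphs, or 2-dot product graphs. There is an absolute constant $c$ such that, for all large $n$,*
$$\operatorname{lab}_{\mathcal G}(n)\ \ge\ \frac{(\log n)^2}{2^{\,c\sqrt{\log\log n\,\cdot\,\log\log\log n}}}\ =\ (\log n)^{2-o(1)}.$$
*In particular, none of these classes has an implicit representation.*

To our knowledge these are the first explicit counterexamples to the Implicit Graph Conjecture. Sign-rank 3 is the exact threshold: graphs of sign-rank 2 are incidence graphs of points and arcs on a circle, and these have $O(\log n)$-bit labels.

When the halfplanes have few directions, our bound is tight.

**Theorem 2.** *Fix $\varepsilon>0$. Let $\mathcal H_k$ be the class of incidence graphs of points and halfplanes whose boundary lines have at most $k$ directions. For all large $n$ and all $1\le k\le(\log n)^{1-\varepsilon}$,*
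$$\operatorname{lab}_{\mathcal H_k}(n)=\Theta(k\log n),$$
*with absolute implied constants.*

In higher dimensions, no fixed power of $\log n$ suffices, even for graphs without 4-cycles.

**Theorem 3.** *There is an absolute constant $c>0$ with the following property. For every sufficiently large fixed $d$, the class $\mathcal G$ of $C_4$-free bipartite graphs of sign-rank at most $d$ satisfies, for all large $n$,*
$$\operatorname{lab}_{\mathcal G}(n)\ \ge\ (\log n)^{c\log d/\log\log d}.$$

Every $C_4$-free bipartite class is stable. So in the theorem of Harms and Zamaraev, stability cannot be dropped (Theorem 1), and sign-rank 3 cannot be replaced by an arbitrary constant (Theorem 3).

### Method

We choose a random configuration in $K$ stages. At each stage, each point is tested against one halfspace, and the answer is a fresh random bit. We arrange that the labels of all halfspaces used so far for this point reveal little about that bit. The label of the point must then supply $\Omega(K)$ bits.

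Each stage is analysed by counting on small subgraphs. Different stages use different subgraphs, which is why the total can exceed the global counting bound.

Several ingredients have earlier sources. Accumulating information level by level in a tree is inspired by the lower bound for distance labels in [GPPR04]. The counting step resembles lower bounds for simultaneous messages [BGKL03]. Section 3 uses the two-prime set system of Frankl–Wilson and Alon [FW81, Alo98], in the manner of matching-vector codes [Efr12]. Section 5 uses set systems with small intersections, as in [NW94], and a generic projection, as in [GHIS25]. The proofs below are self-contained.

## 2. An entropy lemma

Let $P$ and $Q$ be disjoint, non-empty finite sets. Let $\xi_1,\dots,\xi_K$ be independent random variables, each taking finitely many values. Write $\xi_{<\tau}=(\xi_1,\dots,\xi_{\tau-1})$, and define $\xi_{\le\tau}$ similarly. Let $G$ be a bipartite graph with sides $P,Q$ that is determined by $\xi_{\le K}$.

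We say that $G$ *has $w$-bit labels* if there is a single decoder such that every possible outcome of $G$ has a $w$-bit labeling that is decoded correctly on all pairs in $P\times Q$. We will use the following immediate observation.

> **(∗)** Suppose that $|P|+|Q|\le n$, and that every outcome of $G$ can be made a member of $\mathcal G$ by adding edges inside $P$ and inside $Q$. Then $G$ has $\operatorname{lab}_{\mathcal G}(n)$-bit labels.

**Lemma 4.** *Suppose that for each $p\in P$ and $\tau\in[K]$ we are given a vertex $q_\tau(p)\in Q$, called a probe, that is determined by $\xi_{<\tau}$. Suppose that the bit*
$$\beta_\tau(p)=\mathbf 1[\,p\text{ is adjacent to }q_\tau(p)\,]$$
*is determined by $\xi_{\le\tau}$.*

*Suppose also that, for every $\tau$ and every value of $\xi_{<\tau}$, there are disjoint subsets of $P$, called blocks, that cover at least half of $P$, and that each block $S$ satisfies:*

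**(a)** *conditioned on this value of $\xi_{<\tau}$, the bits $\beta_\tau(p)$, $p\in S$, are independent and uniform;*

**(b)** *the set $R(S)=\{q_\sigma(p):p\in S,\ \sigma\le\tau\}$ has at most $|S|/K$ elements.*

*If $G$ has $w$-bit labels, then $w\ge K/3$.*

**Proof.** We may assume $w\le K$. Fix a valid labeling $\ell$ for each outcome of $G$, so that $\ell$ is a function of $\xi_{\le K}$. Put
$$W_\tau(p)=\big(\xi_{<\tau},\ \ell(q_1(p)),\dots,\ell(q_\tau(p))\big)\quad(\tau\le K),\qquad W_{K+1}(p)=\xi_{\le K}.$$
The decoder recovers $\beta_\tau(p)$ from $\ell(p)$ and $W_\tau(p)$. Also, $W_{\tau+1}(p)$ determines both $W_\tau(p)$ and $\beta_\tau(p)$. Writing $H$ for Shannon entropy, we get
$$
\begin{aligned}
H(\ell(p)\mid W_\tau(p))
&=H(\beta_\tau(p)\mid W_\tau(p))+H(\ell(p)\mid W_\tau(p),\beta_\tau(p))\\
&\ge H(\beta_\tau(p)\mid W_\tau(p))+H(\ell(p)\mid W_{\tau+1}(p)).
\end{aligned}
$$
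Summing over $\tau$ gives
$$w\ \ge\ \sum_{\tau=1}^K H(\beta_\tau(p)\mid W_\tau(p)).\tag{1}$$

Now fix $\tau$, condition on a value of $\xi_{<\tau}$, and let $H'$ denote entropy under this conditioning. Let $S$ be a block. Then $R(S)$ is a fixed set of vertices. Let $Z$ be the list of their labels, so that $H'(Z)\le w|S|/K$ by (b). For $p\in S$, the variable $W_\tau(p)$ is a function of $Z$. By subadditivity and (a),
$$\sum_{p\in S}H'(\beta_\tau(p)\mid W_\tau(p))\ \ge\ H'\big((\beta_\tau(p))_{p\in S}\mid Z\big)\ \ge\ |S|\Big(1-\frac wK\Big).$$
Sum over the blocks and average over $\xi_{<\tau}$ to obtain
$$\sum_{p\in P}H(\beta_\tau(p)\mid W_\tau(p))\ \ge\ \frac{|P|}{2}\Big(1-\frac wK\Big).$$
Averaging (1) over $p$ now gives $w\ge(K-w)/2$. ∎

## 3. Grid systems

A *$(t,m)$-grid system* consists of finite sets $\Gamma,I,J$ with $|I|,|J|\ge m$, maps $\lambda_1,\dots,\lambda_t:\Gamma\to I\times J$, and, for each $s\in[t]$, a partition of $\Gamma$ into *$s$-grids*. Each $s$-grid has a bijective parametrization $(u,v)\mapsto\nu(u,v)$ by $I\times J$ such that:

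- **(G1)** $\lambda_s$ is injective on the grid;
- **(G2)** for each $r\ne s$, the function $\lambda_r(\nu(u,v))$ depends only on $u$ or only on $v$.

We need a grid system in which $\log|\Gamma|$ is much smaller than $t$.

**Lemma 5.** *For all $t\ge16$ and $m\ge2$ there is a $(t,m)$-grid system with*
$$1\le \log|\Gamma|\le 2^{O(\sqrt{\log t\,\log\log t})}\,\log m.$$

**Proof.** Let $p_1$ be the least prime with $(p_1/2)^{p_1^2}\ge t$, so that $p_1\ge3$. By Bertrand's postulate, $p_1=O(\sqrt{\log t/\log\log t})$, and there is a prime $p_2$ with $p_1<p_2<2p_1$. We have
$$\binom{p_1^3}{p_1p_2-1}\ge\Big(\frac{p_1^3}{p_1p_2-1}\Big)^{p_1p_2-1}\ge (p_1/2)^{p_1^2}\ge t.$$
So we can choose distinct sets $A_1,\dots,A_t\subseteq[p_1^3]$, each of size $p_1p_2-1$.

Let $\mu=\lceil\log m\rceil$, $I=\mathbb F_{p_1}^{\mu}$ and $J=\mathbb F_{p_2}^{\mu}$. Let $\Gamma$ be the additive group of pairs $(x,y)$ of the following form. The vector $x$ has an entry $x_T\in I$ for each $(p_1-1)$-subset $T$ of $[p_1^3]$. The vector $y$ has an entry $y_T\in J$ for each $(p_2-1)$-subset $T$ of $[p_1^3]$. Then
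$$\log|\Gamma|\le 2p_1^{6p_1}\mu\log p_2,$$
which gives the stated bound.

Define
$$\lambda_s(x,y)=\Big(\sum_{T\subseteq A_s}x_T,\ \sum_{T\subseteq A_s}y_T\Big).$$
Let $\iota_s(u,v)\in\Gamma$ have $x_T=u$ and $y_T=v$ whenever $T\subseteq A_s$, and all other entries zero. Both $\lambda_s$ and $\iota_s$ are homomorphisms. With $z=|A_r\cap A_s|$,
$$\lambda_r(\iota_s(u,v))=\left(\binom z{p_1-1}u,\ \binom z{p_2-1}v\right).$$

For a prime $p$, the number $\binom z{p-1}=z(z-1)\cdots(z-p+2)/(p-1)!$ is nonzero modulo $p$ exactly when $z\equiv-1\pmod p$. So both coefficients are nonzero in their respective fields exactly when $z\equiv-1\pmod{p_1p_2}$. Since $0\le z\le p_1p_2-1$, this happens exactly when $r=s$.

Thus $\lambda_s\circ\iota_s$ is a bijection, while for $r\ne s$ the map $\lambda_r\circ\iota_s$ depends on at most one argument. Take the $s$-grids to be the cosets of the image of $\iota_s$, parametrized by $\nu(u,v)=\nu_0+\iota_s(u,v)$ for a coset representative $\nu_0$. ∎

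## 4. The planar lower bound

**Proposition 6.** *Let $k,t\ge1$, and suppose that $\Gamma$ carries a $(t,m)$-grid system with $m\ge4(kt)^2$. Then there is a random point–halfplane incidence graph, with $k$ boundary directions and at most $9k\,4^t|\Gamma|^k$ vertices, that has $w$-bit labels only if $w\ge kt/3$.*

**Proof.** We apply Lemma 4 with $K=kt$ stages. The stages are the pairs $(j,s)\in[k]\times[t]$ in lexicographic order. The random variable of stage $(j,s)$ is a uniformly random function $f_{j,s}:I\times J\to\{0,1\}$.

**Step 1: the configuration.** Put $M=4^t$ and $\delta_s=4^{t-s}$. We will use the estimates
$$\sum_{r\ge s}2\delta_r<\tfrac83\delta_s,\qquad \sum_{r>s}2\delta_r<\tfrac23\delta_s.\tag{2}$$
For $\nu\in\Gamma$, define
$$h_j^{<s}(\nu)=\sum_{r<s}2\delta_r\,f_{j,r}(\lambda_r(\nu)),\qquad h_j(\nu)=h_j^{<t+1}(\nu).$$
By (2), these are integers in $[0,M)$.

Let $P=\Gamma^k\times[4M]$. Represent $p=(x_1,\dots,x_k,a)\in P$ by the point
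$$(X,Y)=\Big(a,\ \sum_{i=1}^kM^{k-i}h_i(x_i)\Big).$$
Thus $h_1(x_1),\dots,h_k(x_k)$ are the base-$M$ digits of $Y$.

Let $Q$ consist of all tuples $(j;x_1,\dots,x_{j-1};b)$ with $j\in[k]$, $x_i\in\Gamma$ and $b\in[5M]$. Represent such a tuple by the halfplane
$$Y+M^{k-j}X\ >\ \sum_{i<j}M^{k-i}h_i(x_i)+M^{k-j}b-\tfrac12.\tag{3}$$

Let $G$ be the incidence graph. There are $k$ directions, and $|P|+|Q|\le9kM|\Gamma|^k$. The points have integer coordinates, so none lies on a boundary line. Coinciding points or halfplanes can therefore be separated by small translations without changing $G$.

Suppose that a point and a halfplane have the same $x_1,\dots,x_{j-1}$. The left side of (3) minus the right side is then
$$M^{k-j}\big(a+h_j(x_j)-b\big)+\sum_{i>j}M^{k-i}h_i(x_i)+\tfrac12.$$
The sum over $i>j$ lies in $[0,M^{k-j}-1]$. Hence
$$(x_1,\dots,x_k,a)\text{ is adjacent to }(j;x_1,\dots,x_{j-1};b)\iff a+h_j(x_j)\ge b.\tag{4}$$

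**Step 2: the probes.** For $p=(x_1,\dots,x_k,a)$, put
$$y_{j,s}(p)=a+h_j^{<s}(x_j).$$
Let $b_{j,s}(p)$ be the unique multiple of $\delta_s$ in the interval $\big(y_{j,s}(p)+\delta_s,\ y_{j,s}(p)+2\delta_s\big]$. It lies in $[5M]$ by (2). Define
$$q_{j,s}(p)=\big(j;\ x_1,\dots,x_{j-1};\ b_{j,s}(p)\big).$$
This probe depends only on stages before $(j,s)$.

If $f_{j,s}(\lambda_s(x_j))=1$, then $a+h_j(x_j)\ge y_{j,s}(p)+2\delta_s\ge b_{j,s}(p)$. If it equals $0$, then (2) gives $a+h_j(x_j)<y_{j,s}(p)+\delta_s<b_{j,s}(p)$. By (4),
$$\beta_{j,s}(p)=f_{j,s}(\lambda_s(x_j)).\tag{5}$$
In particular, this bit does not depend on later stages.

**Step 3: the blocks.** Fix a stage $(j,s)$ and the outcomes of all earlier stages. By (G2), on each $s$-grid we can write
$$h_j^{<s}(\nu(u,v))=\varphi(u)+\psi(v),$$
where $\varphi$ and $\psi$ take integer values in $[0,M)$. Indeed, let $\varphi$ collect the summands that depend only on $u$, and let $\psi$ collect the rest.

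For each $s$-grid, each choice of $(x_i)_{i\ne j}$, and each integer $a_0$, form the set
$$S=\Big\{\big(x_1,\dots,x_{j-1},\ \nu(u,v),\ x_{j+1},\dots,x_k,\ a_0-\varphi(u)\big):(u,v)\in I\times J\Big\}.$$
These sets have size $|I||J|$ and partition $\Gamma^k\times\mathbb Z$. The blocks are those contained in $P$. Within one set the last coordinate varies by less than $M$. So the blocks cover every point with $M<a\le3M$, and hence at least half of $P$.

Condition (a) follows from (5) and (G1): the bits on a block are values of $f_{j,s}$ at distinct arguments.

For condition (b), observe that on a block
$$a=a_0-\varphi(u),\qquad y_{j,s}=a_0+\psi(v).$$
So $a$ takes at most $|I|$ values, and $y_{j,s}$ takes at most $|J|$ values. We count the probes of each stage up to $(j,s)$.

- *Stages $(i,r)$ with $i<j$.* The coordinates $x_1,\dots,x_i$ are constant on $S$, so the probe is determined by $a$. There are at most $|I|$ such probes.
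- *Stages $(j,r)$ with $r\le s$.* The probe is determined by $b_{j,r}(p)$. By (2), $0\le y_{j,s}(p)-y_{j,r}(p)<\frac83\delta_r$. Therefore
$$-\tfrac53\delta_r<b_{j,r}(p)-y_{j,s}(p)\le2\delta_r.$$
Since $b_{j,r}(p)$ is a multiple of $\delta_r$, it has at most four possible values for each value of $y_{j,s}(p)$. There are at most $4|J|$ such probes.

As $|I|,|J|\ge4K^2$, we conclude that
$$|R(S)|\le K\max(|I|,4|J|)\le |I||J|/K=|S|/K.$$
Lemma 4 gives $w\ge K/3$. ∎

### Choice of parameters

For large $n$, take $t=\lfloor\frac14\log n\rfloor$ and $m=\lceil4(\log n)^4\rceil$. Lemma 5 gives a grid system with
$$\log|\Gamma|\le2^{O(\sqrt{\log\log n\,\cdot\,\log\log\log n})}.$$
Put $k_0=\lfloor\log n/(4\log|\Gamma|)\rfloor$. For $1\le k\le k_0$ we have $m\ge4(kt)^2$ and
$$9k\,4^t|\Gamma|^k\le9\,n^{3/4}\log n\le n.$$
Thus, for every $1\le k\le k_0$, the graph $G$ of Proposition 6 has at most $n$ vertices and needs labels of length
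$$w\ \ge\ \tfrac k3\big\lfloor\tfrac14\log n\big\rfloor.\tag{6}$$

**Proof of Theorem 2.** For large $n$ we have $(\log n)^{1-\varepsilon}\le k_0$, so (6) gives the lower bound. For the upper bound, each point stores the rank of its projection onto each of the $k$ normal directions. Each halfplane stores the index of its direction, its side, and a threshold rank. ∎

**Proof of Theorem 1.** With $k=k_0$, inequality (6) is the claimed bound for point–halfplane incidence graphs. By (∗), it remains to realize the adjacencies between $P$ and $Q$ in each of the other classes. Write the halfplane (3) as $Y+\rho X>\theta$, and note that $\theta>0$.

*Sign-rank 3.* The matrix with entries $\langle(X,Y,1),(\rho,1,-\theta)\rangle$ has rank at most 3 and the required signs.

*2-dot product graphs.* Assign the vector $(X,Y)$ to a point, and $(\rho,1)/\theta$ to a halfplane.

*Segment intersection graphs.* Replace each halfplane by the part of its boundary line with $0\le X\le4M+1$. Replace each point by a vertical segment that starts at the point and ends below all these boundary segments. A vertical segment meets a boundary segment exactly when the point lies in the halfplane.

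*Unit disk graphs, and hence disk graphs.* For each halfplane, fix a boundary point $o$ and let $\mathbf n$ be its inward unit normal. For a point $z$ and $R>0$,
$$\|z-(o+R\mathbf n)\|^2-R^2=\|z-o\|^2-2R\langle z-o,\mathbf n\rangle.$$
There are finitely many pairs, and no point lies on a boundary. So for one sufficiently large $R$, this quantity is negative for all incident pairs and positive for all other pairs. Place disks of diameter $R$ at all the points $z$ and all the centers $o+R\mathbf n$, and rescale. ∎

## 5. Higher sign-rank: proof of Theorem 3

We build a random subgraph of an incidence graph of points and affine subspaces. Stage $\tau$ uses the cosets of a subspace $U_\tau$, and keeps an incidence at the point $z$ when a random function $c_\tau(z)$ is positive. The function $c_\tau$ will have independent signs on each block of stage $\tau$, as Lemma 4 requires. On the cosets used by later stages it will lie in a fixed space of bounded dimension, which keeps the sign-rank bounded.

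Fix an integer $e\ge2$, and let $B$ be sufficiently large in terms of $e$. In this section, implied constants may depend on $e$.

### 5.1 Stages and a set system

The stages are the $K=B^e$ strings $\tau\in[B]^e$, in lexicographic order. A *node* is a non-empty string over $[B]$ of length at most $e$. Let $\mathrm{Pre}(\tau)$ be the set of the $e$ non-empty prefixes of $\tau$, and put
$$\mathrm{Left}(\tau)=\{\tau\}\cup\{(\tau_1,\dots,\tau_{j-1},a):j\in[e],\ 1\le a<\tau_j\}.$$
By the definition of lexicographic order,
$$\mathrm{Pre}(\sigma)\cap\mathrm{Left}(\tau)\ne\emptyset\iff\sigma\le\tau.\tag{7}$$

An *atom* is a triple $\alpha=(v,i,r)$, where $v$ is a node, $i\in[2e]$ and $r\in\{0,\dots,e\}$. Its *type* is $(|v|,i,r)$. There are $O(B^e)$ atoms and $E=2e^2(e+1)$ types.

Let $\mathcal A_\tau$ be the set of atoms with $v\in\mathrm{Pre}(\tau)$, and let $\mathcal B_\tau$ be the set of atoms with $v\in\mathrm{Left}(\tau)$. Then $\mathcal A_\tau$ contains exactly one atom of each type, and $|\mathcal B_\tau|=O(B)$. By (7), $\mathcal A_\tau$ and $\mathcal B_\sigma$ are disjoint when $\sigma<\tau$.

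Put $m=(e+1)B^2$ and $\Omega=[2m]\times[B^4]$.

**Lemma 7.** *There are sets $T_\alpha\subseteq\Omega$ of size $2m$, one for each atom, such that*
$$\sum_{\alpha\in\mathcal X}\Big|T_\alpha\cap\bigcup_{\alpha'\in\mathcal Y}T_{\alpha'}\Big|\le2e$$
*for every pair $(\mathcal X,\mathcal Y)$ of one of the following forms:*

1. *$(\mathcal A_\tau,\mathcal B_\sigma)$ with $\sigma<\tau$;*
2. *$(\{\alpha\},\mathcal B_\tau\setminus\{\alpha\})$ with $\alpha\in\mathcal B_\tau$;*
3. *$(\{\alpha\},\{\alpha'\})$ with $\alpha\ne\alpha'$.*

**Proof.** Let the $T_\alpha$ be the graphs of independent uniformly random functions $[2m]\to[B^4]$. In each listed pair, $\mathcal X$ and $\mathcal Y$ are disjoint, $|\mathcal X|=O(1)$ and $|\mathcal Y|=O(B)$.

Condition on the functions indexed by $\mathcal Y$. The sum then counts the successes in $O(B^2)$ independent trials, each with success probability $O(B^{-3})$. So it exceeds $2e$ with probability $O(B^{-2e-1})$. There are $O(B^{2e})$ pairs, and a union bound finishes the proof. ∎

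### 5.2 The random graph

Work in $\mathbb R^D$, with one coordinate for each element of $\Omega$ and one for each type. Thus $D=O(B^6)$. Let $t_\alpha\in\{0,1\}^D$ be the indicator vector of $T_\alpha\cup\{\mathrm{type}(\alpha)\}$. Define
$$u_{\tau,v,i}=t_{(v,i,0)}+\sum_{r=1}^e\tau_r\,t_{(v,i,r)},\qquad 
U_\tau=\operatorname{span}_{\mathbb R}\{u_{\tau,v,i}:v\in\mathrm{Pre}(\tau),\ i\in[2e]\}.$$

For any stages $\sigma,\tau$, the vectors $t_\alpha$ with $\alpha\in\mathcal A_\sigma\cup\mathcal A_\tau$ are linearly independent. Indeed, there are at most $2E$ of them and $2m>4eE$, so by Lemma 7(3) each has a nonzero coordinate at which all the others vanish. Hence each $U_\tau$ has dimension $g=2e^2$.

Moreover,
$$U_\sigma\cap U_\tau=\{0\}\qquad(\sigma\ne\tau).\tag{8}$$
To see this, expand a vector of the intersection in these independent vectors. For each $(v,i)$, its coefficients on $t_{(v,i,0)},\dots,t_{(v,i,e)}$ form a multiple of $(1,\sigma_1,\dots,\sigma_e)$ and also a multiple of $(1,\tau_1,\dots,\tau_e)$. So they are zero.

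Next we define the random functions. Fix $\tau$. By Lemma 7(2), for each $\alpha\in\mathcal B_\tau$ the set $T_\alpha$ has at least $2m-2e\ge m$ *private* elements, meaning elements that lie in no other $T_{\alpha'}$ with $\alpha'\in\mathcal B_\tau$. In particular, the vectors $t_\alpha$, $\alpha\in\mathcal B_\tau$, are linearly independent.

For each $\kappa\in\{0,\dots,m-1\}^{\mathcal B_\tau}$, choose $\kappa_\alpha$ private elements from each $T_\alpha$. Let $y_{\tau,\kappa}\in\{0,1\}^D$ be the indicator vector of all the chosen elements. Then
$$\langle y_{\tau,\kappa},t_\alpha\rangle=\kappa_\alpha\qquad(\alpha\in\mathcal B_\tau).\tag{9}$$
Let $\omega$ be a primitive complex $m$-th root of unity, and let the $\gamma_{\tau,\kappa}$ be independent standard complex Gaussians. For $z\in\mathbb Z^D$, put
$$c_\tau(z)=\operatorname{Re}\sum_\kappa\gamma_{\tau,\kappa}\,\omega^{\langle y_{\tau,\kappa},z\rangle}.$$

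Let $P=[B^{10}]^D$. Let $Q$ consist of the pairs $(\tau,F)$, where $F$ is a coset of $U_\tau$ that meets $P$. Define $G$ by
$$z\text{ is adjacent to }(\tau,F)\iff z\in F\text{ and }c_\tau(z)>0.$$
We discard the null event that $c_\tau(z)=0$ for some $\tau$ and some $z\in P$.

By (8), two distinct members of $Q$ have at most one common neighbor, so $G$ is $C_4$-free. Its number of vertices is at most
$$(K+1)B^{10D}=2^{O(B^6\log B)}.\tag{10}$$

### 5.3 The sign-rank is bounded

**Lemma 8.** *Every outcome of $G$ has sign-rank at most*
$$d_e=1+2\binom{E+2e}{2e}+\binom{g+3}{2}.$$

**Proof.** Consider the functions $z\mapsto\omega^{\sum_\chi n_\chi z_\chi}$ on $P$, where $\chi$ ranges over the types and the $n_\chi$ are non-negative integers with sum at most $2e$. Let $V$ be the real span of their real and imaginary parts. Then $\dim V\le2\binom{E+2e}{2e}$.

Fix $(\tau,F)\in Q$ and a point $z_0\in F\cap P$. For $z\in F\cap P$, the vector $z-z_0$ is a linear combination of the $t_\alpha$ with $\alpha\in\mathcal A_\tau$. These atoms have distinct types, so the coefficient of $t_\alpha$ is $(z-z_0)_{\mathrm{type}(\alpha)}$. Hence, on $F\cap P$,
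$$\langle y_{\sigma,\kappa},z\rangle=\text{constant}+\sum_{\alpha\in\mathcal A_\tau}\langle y_{\sigma,\kappa},t_\alpha\rangle\,z_{\mathrm{type}(\alpha)}.$$
If $\sigma<\tau$, the coefficients $\langle y_{\sigma,\kappa},t_\alpha\rangle$ are non-negative integers whose sum is at most $2e$, by Lemma 7(1). Therefore each $c_\sigma$ with $\sigma<\tau$ agrees on $F\cap P$ with a member of $V$.

Identify the stages with $1,\dots,K$ in order, and put $Y=\sum_\sigma\eta^\sigma c_\sigma$. Choose $\eta>0$ so small that $\sum_{\sigma\ge\tau}\eta^\sigma c_\sigma(z)$ has the sign of $c_\tau(z)$ for all $\tau$ and all $z\in P$. By the previous paragraph, some $\Phi_{\tau,F}\in V$ agrees with $\sum_{\sigma<\tau}\eta^\sigma c_\sigma$ on $F\cap P$. So $Y-\Phi_{\tau,F}$ has the sign of $c_\tau$ on $F\cap P$.

It remains to make the entries outside $F$ negative. Choose a linear map $\pi:\mathbb R^D\to\mathbb R^{g+1}$ that is injective on every subspace $U_\tau+\mathbb R(z-z')$ with $z,z'\in P$. A generic map works, because there are finitely many such subspaces and each has dimension at most $g+1$. Let $\psi_\tau$ be a linear functional on $\mathbb R^{g+1}$ with kernel $\pi(U_\tau)$. For $z\in P$, we then have $\psi_\tau(\pi(z-z_0))=0$ exactly when $z\in F$.

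For sufficiently large $\Lambda$, the matrix with entries
$$Y(z)-\Phi_{\tau,F}(z)-\Lambda\,\psi_\tau(\pi(z-z_0))^2$$
is therefore positive on the edges of $G$ and negative on its non-edges. Each column lies in the span of $Y$, of $V$, and of the polynomials of degree at most 2 in the $g+1$ coordinates of $\pi(z)$. This span has dimension at most $d_e$. ∎

### 5.4 The labels are long

**Lemma 9.** *If $G$ has $w$-bit labels, then $w\ge B^e/3$.*

**Proof.** Let $\xi_\tau$ be the table of signs of $c_\tau$ on $P$. These tables are independent and determine $G$. Use the probes $q_\tau(z)=(\tau,z+U_\tau)$, so that $\beta_\tau(z)=\mathbf 1[c_\tau(z)>0]$.

Fix $\tau$. The vectors $t_\alpha$, $\alpha\in\mathcal B_\tau$, are linearly independent. So the lattice they generate, and hence also $\mathbb Z^D$, can be partitioned into sets of the form
$$S=\Big\{z_0+\sum_{\alpha\in\mathcal B_\tau}\theta_\alpha t_\alpha:\ \theta\in\{0,\dots,m-1\}^{\mathcal B_\tau}\Big\}.$$
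The blocks are the sets of this partition that lie in $P$. Each set has $\ell_\infty$-diameter at most $m|\mathcal B_\tau|=O(B^3)$. So the fraction of $P$ left uncovered is $O(DB^3/B^{10})=O(1/B)$, which is less than $1/2$.

*Condition (a).* By (9), at the point of $S$ with parameter $\theta$, the value of $c_\tau$ is the real part of
$$\sum_\kappa\gamma_{\tau,\kappa}\,\omega^{\langle y_{\tau,\kappa},z_0\rangle}\,\omega^{\langle\kappa,\theta\rangle}.$$
The vector of these sums is obtained from $(\gamma_{\tau,\kappa})_\kappa$ by multiplying by phases and applying a discrete Fourier transform. This map is a scalar multiple of a unitary map. So the sums are independent centered complex Gaussians, and the signs of their real parts are independent and uniform.

*Condition (b).* Let $\sigma\le\tau$. By (7), there is a node $v\in\mathrm{Pre}(\sigma)\cap\mathrm{Left}(\tau)$. For each $i\in[2e]$, the parameters $(\theta_{(v,i,0)},\dots,\theta_{(v,i,e)})$ range over the cube $\{0,\dots,m-1\}^{e+1}$. Adding $(1,\sigma_1,\dots,\sigma_e)$ to them moves the point by $u_{\sigma,v,i}\in U_\sigma$, and so does not change its probe $q_\sigma$.

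Partition the cube into maximal arithmetic progressions with this difference. The first term of each progression has a coordinate smaller than $B$. So the number of progressions is at most
$$(e+1)Bm^e=m^{e+1}/B.$$
This saves a factor $B$ in each of $2e$ disjoint groups of parameters. Hence $q_\sigma$ takes at most $|S|/B^{2e}=|S|/K^2$ values on $S$. Summing over $\sigma\le\tau$ gives $|R(S)|\le|S|/K$.

Lemma 4 now gives $w\ge K/3$. ∎

**Proof of Theorem 3.** Since $E=2e^2(e+1)$ and $g=2e^2$, we have $d_e\le2^{c_1e\log e}$ for an absolute constant $c_1$. So for large $d$ we can choose $e\ge c_2\log d/\log\log d$ with $d_e\le d$, where $c_2>0$ is absolute.

Take $B=\lfloor(\log n)^{1/7}\rfloor$. For large $n$, the graph $G$ has at most $n$ vertices by (10). It is $C_4$-free, and it has sign-rank at most $d$ by Lemma 8. By (∗) and Lemma 9,
$$\operatorname{lab}_{\mathcal G}(n)\ge B^e/3\ge(\log n)^{e/8}$$
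for all large $n$. ∎

## 6. What remains open

For unit disk graphs, the optimal label length now lies between $(\log n)^{2-o(1)}$ and $n^{1/3+o(1)}$. We do not know whether every fixed semialgebraic class has polylogarithmic labels. If it does, Theorem 3 shows that the exponent must depend on the class. Our arguments rely on inequalities, and they give no superlogarithmic bound for exact point–line incidence graphs.
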